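\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\hh}{\mathbf h}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Lyapunov spectrum and entropy formula for cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Ledrappier--Young formula for arbitrary cellular automata. In dimension one, the entropy of a shift-ergodic invariant measure is the sum of the positive speeds at which perturbations travel, counted with multiplicities given by Hausdorff dimensions. This gives the exact relation between entropy and Lyapunov exponents that Wolfram asked for. In higher dimensions a similar formula computes Burguet's rescaled entropy of every shift-invariant measure preserved by the automaton. Commuting automata have a joint Lyapunov spectrum, so that their entropy is subadditive. Finally we show that entropy is an $L^1$-seminorm for every $\Z^n$-action by homeomorphisms which contains an expansive element.
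\end{abstract}

\maketitle

\section{Introduction}

We express the entropy of a cellular automaton (CA) through the speeds at which it spreads perturbations. Several commuting automata in any dimension will be treated below, but we begin with a single CA $f$ on a subshift $X\subset\cA^\Z$. Let $\mu$ be an $f$-invariant probability measure which is invariant and ergodic for the shift $\sigma$. One may think of a surjective CA on the full shift with the uniform measure.

A \textbf{right perturbation} of $x\in X$ is a point $y\in X$ with $y_i=x_i$ for all $i<0$. Its front at time $n$ and its \textbf{Lyapunov exponent} are
$$\ell_n(x,y)=\sup\{j\in\Z,\ (f^nx)_{-j}\neq (f^ny)_{-j}\},\qquad \lambda(x,y)=\limsup_n\frac{\ell_n(x,y)}{n}\in[-\infty,+\infty).$$
Let $W^+_\alpha(x)$ be the set of right perturbations of $x$ which have exponent less than $\alpha$ and are generic for $\mu$, i.e.\ have the pattern frequencies prescribed by $\mu$ (see Section \ref{haus}). Exchanging left and right defines $W^-_\alpha(x)$. These sets play the role of the Oseledets filtration. Hausdorff dimensions refer to the distance $e^{-\min\{|i|,\ y_i\neq y'_i\}}$, and $t^+=\max(t,0)$.

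\begin{theorem}\label{one}
There are measures $m^+$ and $m^-$ on $\R$, each of mass $h_\mu(\sigma)$, such that for $\mu$-almost every $x$
$$\forall\alpha\in\R,\quad \dim_HW^\pm_\alpha(x)=m^\pm\big((-\infty,\alpha)\big),$$
and
$$h_\mu(f)=\int\lambda^+\,dm^+(\lambda)+\int\lambda^+\,dm^-(\lambda).$$
\end{theorem}

Equivalently, for almost every $x$,
$$h_\mu(f)=\sum_\pm\int_0^\infty\big(h_\mu(\sigma)-\dim_HW^\pm_\alpha(x)\big)\,d\alpha .$$
Thus the entropy is positive exactly when the perturbations slower than some positive speed have positive codimension. No permutativity, expansiveness or invertibility is assumed.

Finding the exact relation between entropies and Lyapunov exponents is one of the twenty problems of Wolfram \cite{Wo}. Shereshevsky \cite{Sh} and Tisseur \cite{Ti} proved Ruelle inequalities $h_\mu(f)\leq h_\mu(\sigma)(\Lambda^++\Lambda^-)$, where $\Lambda^\pm$ measure the speeds of the fastest perturbations. These are strict in general, because the fastest perturbations may carry little information. In \cite{Ti2} Tisseur obtained an equality by inserting a correcting factor, the density flow, which is defined by counting the cylinders in a dynamical ball. Theorem \ref{one} is instead the counterpart of the formula $h=\sum_i\lambda_i^+\gamma_i$ of Ledrappier and Young \cite{LY} for diffeomorphisms.

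On $\Z^d$ with $d\geq2$ the entropy is often infinite. Following Blanchard and Tisseur \cite{BT}, Burguet \cite{Bu} studied the rescaled entropy
$$h^d_\mu(f,O)=\limsup_n\frac{h_\mu(f,\sP_{nO})}{p(nO)}.$$
Here $O$ is a convex domain, i.e.\ a compact convex neighborhood of $0$ in $\R^d$, $p$ is the perimeter, and $\sP_J$ is the partition according to the coordinates in $J\cap\Z^d$. He proved a Ruelle inequality for this quantity and computed its topological version for permutative automata. We obtain an equality for all automata.

Let $f_1,\dots,f_k$ be commuting CA on a $\Z^d$-subshift, and write $f^v=f_1^{v_1}\cdots f_k^{v_k}$ for $v\in\N^k$, where $0\in\N$. Let $N$ be a rational unit vector, i.e.\ one proportional to an integer vector. For $\alpha\in\R^k$ the \textbf{stable $\sigma$-algebra} $\cS_{N,\alpha}$ is generated by the variables
$$(f^vx)_i,\qquad v\in\N^k,\quad N\cdot i<-\alpha\cdot v .$$
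The atom of $x$ consists of the perturbations supported in $\{N\cdot i\geq0\}$ whose front advances by at most $\alpha\cdot v$ under each $f^v$. We let $\delta_N(\alpha)$ be the information dimension of the conditional measures on these atoms. It is the entropy per site of the slab $\{0\leq N\cdot i<t\}$ given $\cS_{N,\alpha}$, in the limit $t\to\infty$. We denote by $\sigma_O$ the area measure of $O$, the image of the surface measure of $\partial O$ under the outer normal (the counting measure on $\{\pm1\}$ if $d=1$). Inequalities between vectors are meant in every coordinate.

\begin{theorem}\label{two}
Let $\mu$ be invariant under the shift and under $f_1,\dots,f_k$. There is a unique weakly continuous family $(m_N)$ of measures on $\R^k$ of mass $h_\mu(\sigma)$, indexed by the unit sphere of $\R^d$, such that for rational $N$
\begin{equation}\label{distr}
\forall\alpha\in\R^k,\quad m_N\{\lambda<\alpha\}\leq\delta_N(\alpha)\leq m_N\{\lambda\leq\alpha\}.
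\end{equation}
For every $v\in\N^k$ and every convex domain $O$, the upper limit defining the rescaled entropy is a limit and
$$h^d_\mu(f^v,O)=\frac1{p(O)}\iint(\lambda\cdot v)^+\,dm_N(\lambda)\,d\sigma_O(N).$$
\end{theorem}

We call $m_N$ the \textbf{Lyapunov spectrum} in the direction $N$. When $k\geq2$ it is not clear a priori that $\delta_N$ is a distribution function. This fact corresponds to the product structure of entropy for commuting diffeomorphisms, proved by Brown, Rodriguez Hertz and Wang \cite{BRW} after the work of Hu \cite{Hu}. Those proofs rest on Lyapunov charts. A CA has no derivative, and our argument uses only conditional entropy and convexity. For this reason it also applies outside symbolic dynamics.

\begin{theorem}\label{three}
Let $(T^u)_{u\in\Z^n}$ be an action by homeomorphisms of a compact metric space, such that some $T^u$ is expansive. For every invariant probability measure $\mu$ there is a finite compactly supported measure $m$ on the space of linear forms on $\R^n$ with
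$$\forall u\in\Z^n,\quad h_\mu(T^u)=\int|\chi(u)|\,dm(\chi).$$
In particular $h_\mu(T^{u+w})\leq h_\mu(T^u)+h_\mu(T^w)$.
\end{theorem}

The dependence of entropy on the direction was first considered by Milnor \cite{Mi}. Sinai \cite{Si} and Park \cite{Pa} treated the $\Z^2$-action of a one-dimensional CA, for which Park proved continuity. Boyle and Lind \cite{BL} obtained regularity inside expansive components. Theorem \ref{three} includes the nonexpansive directions.

Section \ref{back} collects facts on conditional entropy. In Section \ref{spec} we attach a spectrum to any $\sigma$-algebra which increases along a cone. This is the core of the paper. We apply it to cellular automata in Section \ref{ca} and prove Theorem \ref{two} in Section \ref{form}. Theorems \ref{one} and \ref{three} occupy the last two sections.

\section{Background on conditional entropy}\label{back}

Let $\Gamma\simeq\Z^{d-1}$ act on a standard probability space and preserve the measure. In this section and the next, all $\sigma$-algebras are $\Gamma$-invariant and are taken modulo null sets. For a finite partition $\sQ$ and a finite nonempty $\Lambda\subset\Gamma$, let $\sQ^\Lambda$ be the join of the translates of $\sQ$ by $\Lambda$. We put
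\begin{equation}\label{inf}
\hh(\sQ|\cC)=\inf_\Lambda\frac{H(\sQ^\Lambda|\cC)}{\sharp\Lambda},\qquad \hh(\cB|\cC)=\sup_{\sQ\subset\cB}\hh(\sQ|\cC).
\end{equation}
The infimum is also the limit along large cubes. For $d=1$ the group is trivial and $\hh$ is the usual conditional entropy $H$.

The quantity $\hh(\cB|\cC)$ increases with $\cB$, decreases with $\cC$, and vanishes when $\cB\subset\cC$. It equals $\hh(\sQ|\cC)$ when the translates of $\sQ$ generate $\cB$. We constantly use the following standard properties.
\begin{itemize}
\item $\hh(\cB\vee\cB'|\cC)=\hh(\cB|\cC)+\hh(\cB'|\cB\vee\cC)$.
\item If $\cB_n\uparrow\cB$, then $\hh(\cB_n|\cC)\uparrow\hh(\cB|\cC)$.
\item If $\cC_n\uparrow\cC$ and $\hh(\cB|\cC_1)<\infty$, then $\hh(\cB|\cC_n)\downarrow\hh(\cB|\cC)$.
\end{itemize}
The first two are the relative Abramov--Rokhlin and Kolmogorov--Sinai theorems (see \cite{WZ,Da}). For a finitely generated $\cB$, the third follows from martingale convergence by exchanging two infima. In general one chooses a finitely generated $\cB'\subset\cB$ with $\hh(\cB|\cB'\vee\cC_1)$ small.

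\section{Spectrum of an increasing $\sigma$-algebra}\label{spec}

Assume that the action of $\Gamma$ extends to a measure preserving action of an abelian group $G$ with $G/\Gamma\simeq\Z^{k+1}$, $k\geq1$. Then $\Z^{k+1}$ acts on the $\Gamma$-invariant $\sigma$-algebras and preserves $\hh$. We write $\cB_u$ for the translate of $\cB$ by $u$. For a nonempty set $F\subset\Z^{k+1}$ we let
$$\cB_F=\bigvee_{u\in F}\cB_u,\qquad\text{and}\qquad\cB^u=\cB_{-\N u}.$$
Thus $\cB^u$ is the past of $\cB$ in the direction $u$. Note that $(\cB^u)^w=(\cB^w)^u$ and $(\cB^u)^u=\cB^u$.

Fix a basis $e_0,\dots,e_k$ of $\Z^{k+1}$. In this section the order $u\geq0$ and the sup norm $|u|$ refer to this basis, $\|\cdot\|$ is the dual norm, and $\one=\sum_je_j$.

\subsection{Index and flux}
We call $\cB$ \textbf{admissible} when $\cB\subset\cB_{e_j}$ and $\hh(\cB_{e_j}|\cB)<\infty$ for all $j$. By the chain rule, $w\mapsto\hh(\cB_w|\cB)$ is then additive on $\{w\geq0\}$. It extends to a linear form $\iota_\cB$, the \textbf{index} of $\cB$.

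The function $u\mapsto\hh(\cB_u|\cB)$ is subadditive on $\Z^{k+1}$. It is at most $|u|\,\iota_\cB(\one)$, since $\cB_u\subset\cB_{|u|\one}$. Hence the \textbf{flux}
$$\varphi_\cB(u)=\lim_p\frac1p\hh(\cB_{pu}|\cB)=\inf_p\frac1p\hh(\cB_{pu}|\cB)$$
extends to a nonnegative, convex, positively homogeneous function on $\R^{k+1}$ with Lipschitz constant $\iota_\cB(\one)$. Expanding $\hh(\cB\vee\cB_u|\cB_{-|u|\one})$ in the two possible orders gives $\hh(\cB_u|\cB)-\hh(\cB|\cB_u)=\iota_\cB(u)$. Therefore
\begin{equation}\label{odd}
\varphi_\cB(u)-\varphi_\cB(-u)=\iota_\cB(u).
\end{equation}
From now on $\cB$ is admissible.

\begin{lemma}\label{ind}
Every $\cB_F$ is admissible and $\iota_{\cB_F}(w)\leq\iota_\cB(w)$ for $w\geq0$. If $F$ is finite, then $\iota_{\cB_F}=\iota_\cB$.
\end{lemma}

\begin{proof}
Let $F$ be finite. After a translation we have $0\in F$. For $w\geq0$, both $\cB_F$ and $\cB_w$ lie between $\cB$ and $\cB_{F+w}$, so
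$$\hh(\cB_F|\cB)+\hh(\cB_{F+w}|\cB_F)=\hh(\cB_{F+w}|\cB)=\iota_\cB(w)+\hh(\cB_F|\cB).$$
All terms are finite, and we get $\hh(\cB_{F+w}|\cB_F)=\iota_\cB(w)$. For infinite $F$, the quantity $\hh(\cB_{F+w}|\cB_F)$ is the supremum over finite $F'\subset F$ of $\hh(\cB_{F'+w}|\cB_F)\leq\hh(\cB_{F'+w}|\cB_{F'})=\iota_\cB(w)$.
\end{proof}

The next lemma says that, to first order, the two ends of a long segment carry as much information as the whole segment. Let $[0,p]u=\{0,u,\dots,pu\}$.

\begin{lemma}\label{past}
For all $u\in\Z^{k+1}$ we have $\varphi_\cB(u)=\hh(\cB_u|\cB^u)$. Moreover $\varphi_{\cB_F}\leq\varphi_\cB$ for every $F$.
\end{lemma}

\begin{proof}
By the chain rule
\begin{equation}\label{ces}
\frac1p\hh(\cB_{[0,p]u}|\cB)=\frac1p\sum_{j=0}^{p-1}\hh(\cB_u|\cB_{-[0,j]u})\xrightarrow{p\to\infty}\hh(\cB_u|\cB^u).
\end{equation}
This gives $\varphi_\cB(u)\leq\hh(\cB_u|\cB^u)$. Now let $E=\{0,pu,2pu,\dots,qpu\}$. We have $\cB_{[0,qp]u}\subset\cB_{E+p|u|\one}$, so Lemma \ref{ind} yields
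$$\hh(\cB_{[0,qp]u}|\cB)\leq\hh(\cB_E|\cB)+p|u|\,\iota_\cB(\one)\leq q\,\hh(\cB_{pu}|\cB)+p|u|\,\iota_\cB(\one).$$
The last term does not depend on $q$. Divide by $qp$ and let $q$, then $p$, go to infinity to get the reverse inequality.

For finite $F$, the quantities $\hh(\cB_{F+pu}|\cB_F)$ and $\hh(\cB_{pu}|\cB)$ differ by at most $\hh(\cB_F|\cB)+\hh(\cB|\cB_F)$, so $\varphi_{\cB_F}=\varphi_\cB$. In general the first part gives, with $F'$ ranging over the finite subsets of $F$,
$$\varphi_{\cB_F}(u)=\sup_{F'}\hh(\cB_{F'+u}|\cB_{F-\N u})\leq\sup_{F'}\varphi_{\cB_{F'}}(u)=\varphi_\cB(u).\qedhere$$
\end{proof}

\subsection{Splitting into past and future}
The subdifferential $\partial\varphi_\cB(u)$ is the set of linear forms $\chi\leq\varphi_\cB$ with $\chi(u)=\varphi_\cB(u)$. It depends only on the direction $u/|u|$.

\begin{lemma}\label{sub}
The linear forms $\iota_{\cB^u}$ and $\iota_\cB-\iota_{\cB^{-u}}$ both belong to $\partial\varphi_\cB(u)$. Moreover $\varphi_{\cB^u}(u)=\varphi_\cB(u)$ and $\varphi_{\cB^u}(-u)=0$.
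\end{lemma}

\begin{proof}
We have $(\cB^u)_{-u}\subset\cB^u$ and $(\cB^u)_u=\cB^u\vee\cB_u$. With Lemma \ref{past} this gives the last two equalities. By \eqref{odd} we deduce $\iota_{\cB^u}(u)=\varphi_\cB(u)$. By \eqref{odd} and Lemma \ref{past} we also have $\iota_{\cB^u}\leq\varphi_{\cB^u}\leq\varphi_\cB$. Thus $\iota_{\cB^u}\in\partial\varphi_\cB(u)$. Finally \eqref{odd} shows that $\chi\mapsto\iota_\cB-\chi$ maps $\partial\varphi_\cB(-u)$ onto $\partial\varphi_\cB(u)$.
\end{proof}

\begin{lemma}\label{split}
Fix $\eta>0$ and a finite family of admissible $\sigma$-algebras. The directions of the vectors $u\in\Z^{k+1}\setminus\{0\}$ such that
$$\|\iota_{\cC^u}+\iota_{\cC^{-u}}-\iota_\cC\|<\eta\quad\text{for all $\cC$ in the family}$$
are dense in the unit sphere.
\end{lemma}

\begin{proof}
The convex functions $\varphi_\cC$ are simultaneously differentiable at almost every point. Near such a point all their subdifferentials have diameter less than $\eta$ \cite[Corollary 24.5.1]{Ro}. Apply Lemma \ref{sub}.
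\end{proof}

\subsection{The spectral measure}
Let $\Delta$ be the simplex of linear forms $\chi$ with $\chi(e_j)\geq0$ for all $j$ and $\chi(\one)=1$.

\begin{theorem}\label{abs}
For every admissible $\cB$ there is a unique finite measure $m_\cB$ on $\Delta$ with
$$\forall w\in\R^{k+1},\quad\varphi_\cB(w)=\int\chi(w)^+\,dm_\cB(\chi).$$
It has the following properties:
\begin{enumerate}
\item $\iota_\cB=\int\chi\,dm_\cB(\chi)$;
\item $m_{\cB_F}\leq m_\cB$, with equality when $F$ is finite;
\item $m_{\cB^u}$ coincides with $m_\cB$ on $\{\chi(u)>0\}$ and vanishes on $\{\chi(u)<0\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Uniqueness.} The second derivative of $t\mapsto\varphi_\cB(w-t\one)=\int(\chi(w)-t)^+dm_\cB$ is the image of $m_\cB$ under $\chi\mapsto\chi(w)$. These images determine $m_\cB$ by the Cram\'er--Wold theorem.

\emph{Existence.} We cut $\cB$ in many directions, so that each piece has almost a single exponent. In view of (2) we treat $\cB$ and $\cB'=\cB_F$ with the same cuts. Fix an integer $q\geq1$ and consider the finite family
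$$\mathcal F_q=\{\cB^w,\ (\cB')^w\ :\ w\in\Z^{k+1},\ |w|\leq q\},$$
which contains $\cB$ and $\cB'$. Given $u_1,\dots,u_p$ and $s\in\{\pm1\}^p$, let $\cC(s)=(\cdots(\cC^{s_1u_1})\cdots)^{s_pu_p}$. Cover the unit sphere by $p$ nonempty open subsets of diameter less than $1/q$. Using Lemma \ref{split} with a small enough $\eta$, choose successively $u_j$ with direction in the $j$-th set, the lemma being applied to all the $\sigma$-algebras produced from $\mathcal F_q$ by the first $j-1$ cuts. We obtain
$$\forall\cC\in\mathcal F_q,\quad\Big\|\iota_\cC-\sum_s\iota_{\cC(s)}\Big\|\leq\frac1q .$$
Take $\cC=\cB^w$ and evaluate at $w$. Since $\cB^w(s)=\cB(s)^w$, Lemma \ref{sub} gives
\begin{equation}\label{add}
\Big|\varphi_\cB(w)-\sum_s\varphi_{\cB(s)}(w)\Big|\leq\frac{|w|}q\qquad\text{for }w\in\Z^{k+1},\ |w|\leq q.
\end{equation}

Write $\iota_{\cB(s)}=g_s\chi_s$ with $g_s\geq0$ and $\chi_s\in\Delta$. Then $\sum_sg_s\leq\iota_\cB(\one)+1$. As $\cB(s)=\cB(s)^{s_ju_j}$, the function $\varphi_{\cB(s)}$ vanishes at $-s_ju_j$. By \eqref{odd} it follows that $g_s\chi_s(s_ju_j)\geq0$, and that $\varphi_{\cB(s)}=g_s\chi_s^+$ on each line $\R u_j$. Both functions are $g_s$-Lipschitz, so they differ by at most $2g_s|w|/q$ at any $w$. Together with \eqref{add}, this shows that the measures $m_q=\sum_sg_s\delta_{\chi_s}$ satisfy
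$$\forall w\in\Z^{k+1},\quad\int\chi(w)^+dm_q\xrightarrow{q\to\infty}\varphi_\cB(w).$$
Every weak limit point of $(m_q)$ thus represents $\varphi_\cB$. By uniqueness $m_q$ converges, and its limit is $m_\cB$.

\emph{Properties.} The first one follows from \eqref{odd}. For the second, define $g'_s,\chi'_s,m'_q$ from $\cB'$ in the same way, so that $m'_q\to m_{\cB'}$. Since $\cB'(s)=\cB(s)_F$, we have $g'_s\leq g_s$ by Lemma \ref{ind}.

We claim that $|\chi_s(e_l)-\chi'_s(e_l)|\leq2/q$ for all $l$ whenever $g'_s>0$. Otherwise let $c$ be the mean of these two numbers and $w=e_l-c\one$. Then $0<|w|\leq1$, and $\chi_s(w)$, $\chi'_s(w)$ have opposite signs and absolute value greater than $1/q$. Some $u_j$ has its direction within $1/q$ of that of $w$, so $\chi_s(u_j)\chi'_s(u_j)<0$. This is impossible, since both forms are nonnegative at $s_ju_j$.

Consequently $\int\psi\,dm'_q\leq\int\psi\,dm_q+o(1)$ for every continuous $\psi\geq0$, and $m_{\cB'}\leq m_\cB$. When $F$ is finite the two measures have the same mass $\iota_\cB(\one)$.

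Finally, by Lemma \ref{sub}, $\int\chi(-u)^+dm_{\cB^u}=0$ and $\int\chi(u)^+dm_{\cB^u}=\int\chi(u)^+dm_\cB$. As $m_{\cB^u}\leq m_\cB$, this proves (3).
\end{proof}

\section{Lyapunov spectrum of cellular automata}\label{ca}

\subsection{Half-space $\sigma$-algebras}
Let $X\subset\cA^{\Z^d}$ be a subshift over a finite alphabet, with $(\sigma^bx)_i=x_{i+b}$. A CA is a continuous map of $X$ commuting with $\sigma$. We consider $f_1,\dots,f_k$ and $\mu$ as in Theorem \ref{two}. There is $R\geq1$ such that each $(f_jx)_i$ is a function of the coordinates of $x$ within Euclidean distance $R$ of $i$.

We work in the natural extension. It is the stationary random field $(x(i,v))$, indexed by $G=\Z^d\times\Z^k$, whose rows $x(\cdot,v)$ have law $\mu$ and satisfy $x(\cdot,v+\varepsilon_j)=f_jx(\cdot,v)$. Here $(\varepsilon_j)$ is the canonical basis of $\Z^k$. We identify $x\in X$ with the row $v=0$.

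Fix a rational unit vector $N=\nu/|\nu|$, where $\nu\in\Z^d$ is primitive and $|\nu|$ is its Euclidean norm. Let $\Gamma=\nu^\perp\cap\Z^d$. The map $(i,v)\mapsto(\nu\cdot i,v)$ identifies $G/\Gamma$ with $\Z\times\Z^k$. Let $\cL$ be generated by the $x(i,0)$ with $\nu\cdot i<0$, so that $\cL_{(a,v)}$ is generated by the $x(i,v)$ with $\nu\cdot i<a$. With $r=\lfloor R|\nu|\rfloor$ we choose the basis
$$e_0=(1,0),\qquad e_j=(r,-\varepsilon_j)\quad(1\leq j\leq k).$$

\begin{lemma}\label{adm}
The $\sigma$-algebra $\cL$ is admissible, with $\iota_\cL(e_0)=h_\mu(\sigma)$ and $\iota_\cL(e_j)\leq2r\log\sharp\cA$ for $j\geq1$.
\end{lemma}

\begin{proof}
The inclusions $\cL\subset\cL_{e_j}$ follow from the choice of $r$. The value of $\iota_\cL(e_0)$ is the usual expression of $h_\mu(\sigma)$ by the lexicographic past.

Let $j\geq1$. Let $\cC_p$ be generated by the $x(i,-\varepsilon_j)$ with $-p-r\leq\nu\cdot i<r$, and $\cC'_p$ by the $x(i,0)$ with $-p\leq\nu\cdot i<0$. Then $\cC'_p$ is contained in both $\cC_p$ and $\cL$, so $\hh(\cC_p|\cL)\leq\hh(\cC_p)-\hh(\cC'_p)$. By stationarity this is the difference between the entropies of two slabs whose widths differ by $2r$ orbits of $\Gamma$. It is thus at most $2r\log\sharp\cA$. Finally $\cC_p\uparrow\cL_{e_j}$.
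\end{proof}

A form $\chi\in\Delta$ with $\chi(e_0)>0$ can be written uniquely as
$$\chi(a,v)=\chi(e_0)\,(a+|\nu|\,\lambda\cdot v),\qquad\lambda\in\R^k .$$
We define $m_N$ as the image under $\chi\mapsto\lambda$ of the measure $\chi(e_0)\,dm_\cL(\chi)$. Its mass is $\iota_\cL(e_0)=h_\mu(\sigma)$. If $\chi(e_0)=0$, then $\chi(a,v)=-\sum_jv_j\chi(e_j)\leq0$ for $v\in\R_+^k$. Therefore
\begin{equation}\label{flux}
\forall a\in\R\ \ \forall v\in\R_+^k,\quad\varphi_\cL(a,v)=\int(a+|\nu|\,\lambda\cdot v)^+\,dm_N(\lambda).
\end{equation}
From $0\leq\chi(e_j)=\chi(e_0)(r-|\nu|\lambda_j)$ and Lemma \ref{adm} we get bounds which are uniform in $N$:
\begin{equation}\label{tight}
\lambda_j\leq R\quad m_N\text{-a.e.},\qquad\int(-\lambda_j)^+\,dm_N\leq2R\log\sharp\cA .
\end{equation}

\subsection{Dimension of the stable sets}
We have $\cS_{N,\alpha}=\cL_F$ with $F=\{(\lceil-|\nu|\,\alpha\cdot v\rceil,v),\ v\in\N^k\}$. The dimension described in the introduction is
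$$\delta_N(\alpha)=\lim_p\frac1p\hh(\cL_{pe_0}|\cS_{N,\alpha}).$$

\begin{prop}\label{dim}
This limit exists and satisfies \eqref{distr}.
\end{prop}

\begin{proof}
Write $\cS=\cS_{N,\alpha}$. We first show that the limit is $\iota_\cS(e_0)$. As $\cL\subset\cS$, we have $\hh(\cL_{pe_0}|\cS)\leq p\,\iota_\cS(e_0)$. Conversely, let $F'\subset F$ be finite. Since $F'$ only involves nonnegative times, $\cL_{F'}\subset\cL_{ce_0}$ for some $c$. Hence
$$\hh(\cL_{(p+c)e_0}|\cS)\geq\hh(\cL_{F'+pe_0}|\cS)\geq\sum_{j=0}^{p-1}\hh(\cL_{F'+(j+1)e_0}|\cS_{je_0})=p\,\hh(\cL_{F'+e_0}|\cS).$$
When $F'$ increases to $F$, the last entropy tends to $\iota_\cS(e_0)$. Thus
$$\delta_N(\alpha)=\iota_\cS(e_0)=\int\chi(e_0)\,dm_\cS(\chi).$$

Suppose that $q|\nu|\alpha\in\Z^k$ for some integer $q\geq1$, and let $u_j=(q|\nu|\alpha_j,-q\varepsilon_j)$. Then $F=F_0-\sum_j\N u_j$ with $F_0$ finite, that is $\cS=(\cdots(\cL_{F_0})^{u_1}\cdots)^{u_k}$. By Theorem \ref{abs}, the measure $m_\cS$ is at most $m_\cL$, coincides with it where all $\chi(u_j)$ are positive, and vanishes where one of them is negative. When $\chi(e_0)>0$, the number $\chi(u_j)$ has the sign of $\alpha_j-\lambda_j$. This proves \eqref{distr} for a dense set of $\alpha$. The general case follows because $\delta_N$ is nondecreasing in each variable.
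\end{proof}

\section{Entropy formula}\label{form}

\subsection{Polytopes}
We first reduce the entropy of a large polytope to the fluxes through its faces. For $d=1$ such a decomposition into a left and a right contribution goes back to Sinai \cite{Si}. Fix $b\in\Z^d$ and $v\in\N^k$, and let
$$g=\sigma^bf^v,\qquad\Phi_{b,v}(N)=\int(b\cdot N+\lambda\cdot v)^+\,dm_N(\lambda).$$

\begin{prop}\label{poly}
If the convex domain $O$ is a polytope with rational normals, then
$$\lim_n\frac{h_\mu(g,\sP_{nO})}{n^{d-1}}=\int\Phi_{b,v}\,d\sigma_O .$$
\end{prop}

\begin{proof}
Put $\xi_t(i)=x(i+tb,tv)$ for $t\in\Z$, so that $\xi_{t+1}=g\xi_t$. With $J=nO\cap\Z^d$ we have
$$h_\mu(g,\sP_{nO})=H\big(\xi_1|_J\ \big|\ \mathcal P\big),$$
where $\mathcal P$ is generated by the $\xi_t|_J$ with $t\leq0$.

Each face $F$ of $O$ has a primitive outer normal $\nu_F$ and a lattice $\Gamma_F=\nu_F^\perp\cap\Z^d$, of covolume $|\nu_F|$. The set $J$ is an intersection of half-spaces $U_F=\{i\in\Z^d,\ \nu_F\cdot i<c_F\}$ with integers $c_F=c_F(n)$. Fix an integer $\rho\geq1$ such that $\xi_1(i)$ only involves coordinates of $\xi_0$ in $U_F$ when $\nu_F\cdot i<c_F-\rho$. Let $L_F=\{c_F-\rho\leq\nu_F\cdot i<c_F\}$. On the sites of $J$ outside these layers, $\xi_1$ is $\mathcal P$-measurable.

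Let $E_F$ be a fundamental domain for $\Gamma_F$ in $L_F$, independent of $n$ up to translation. Let $\sQ_F$ be the partition given by $\xi_1|_{E_F}$, and let $\mathcal P_F\supset\mathcal P$ be generated by the $\xi_t|_{U_F}$ with $t\leq0$. By Lemma \ref{past}, applied to $u=(\nu_F\cdot b,v)$, and by \eqref{flux},
$$\varphi_F:=\hh(\sQ_F|\mathcal P_F)=|\nu_F|\,\Phi_{b,v}(\nu_F/|\nu_F|).$$
Let $\Lambda_F$ be the set of $\gamma\in\Gamma_F$ such that $E_F+\gamma$ lies in $J$ and meets no other layer. Then
$$\sharp\Lambda_F=n^{d-1}\operatorname{area}(F)/|\nu_F|+o(n^{d-1}),$$
and the sets $E_F+\Lambda_F$ cover $J\cap\bigcup_FL_F$ up to $o(n^{d-1})$ sites. It remains to show that $H(\xi_1|_J\,|\,\mathcal P)=\sum_F\varphi_F\,\sharp\Lambda_F+o(n^{d-1})$.

For $F'\neq F$ the partition $\sQ_{F'}^{\Lambda_{F'}}$ is $\mathcal P_F$-measurable. The chain rule and \eqref{inf} then give
$$H(\xi_1|_J\,|\,\mathcal P)\geq\sum_FH(\sQ_F^{\Lambda_F}|\mathcal P_F)\geq\sum_F\varphi_F\,\sharp\Lambda_F .$$

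Conversely let $\epsilon>0$. For each $F$ there are a cube $C\subset\Gamma_F$ and a finite collection $\mathsf W$ of the variables generating $\mathcal P_F$ such that $H(\sQ_F^C|\mathsf W)\leq(\varphi_F+\epsilon)\sharp C$. Up to translation they do not depend on $n$. Apart from $o(n^{d-1})$ points, $\Lambda_F$ is tiled by cubes $C+\gamma$ for which the translate of $\mathsf W$ by $\gamma$ is $\mathcal P$-measurable. Summing over the tiles, and bounding the entropy of each remaining site by $\log\sharp\cA$, we get
$$H(\xi_1|_J\,|\,\mathcal P)\leq\sum_F(\varphi_F+\epsilon)\,\sharp\Lambda_F+o(n^{d-1}).\qedhere$$
\end{proof}

\subsection{General convex domains}
\begin{proof}[Proof of Theorem \ref{two}]
The inequalities \eqref{distr} determine $m_N$ for rational $N$, which gives uniqueness. For $d=1$ the theorem follows from Propositions \ref{dim} and \ref{poly}. Assume $d\geq2$.

Let rational unit vectors $N_j$ converge to $N$. Choose rational unit vectors $N^1,\dots,N^d$ such that $0$ is interior to the convex hull of $N,N^1,\dots,N^d$. The simplices
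$$O_j=\{z,\ z\cdot N_j\leq1\text{ and }z\cdot N^l\leq1\text{ for all }l\}$$
converge to a simplex, and the areas of their faces have positive limits. By Proposition \ref{poly}, the integral $\int\Phi_{b,v}\,d\sigma_O$ is monotone in the polytope $O$, and it is homogeneous of degree $d-1$. Since $(1-\epsilon)O_j\subset O_{j'}$ for all large $j,j'$, it converges along $(O_j)$. Therefore $\Phi_{b,v}(N_j)$ converges.

By \eqref{tight} the sequence $(m_{N_j})$ is tight and carried by $(-\infty,R]^k$. All its limit points $m$ thus give the same value to $\int(a+\lambda\cdot v)^+dm$ when $a\in\Z^d\cdot N$ and $v\in\N^k$. By homogeneity and continuity this extends to all $(a,v)\in\R\times\R_+^k$. These integrals determine the law of $\lambda\cdot v$, hence the Laplace transform $\int e^{\lambda\cdot v}dm$ on $\R_+^k$, hence $m$. So $(m_{N_j})$ converges for every such sequence, and $N\mapsto m_N$ extends continuously to the sphere.

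In particular $\Phi_{0,v}$ is continuous. Any convex domain can be approximated from inside and from outside by polytopes with rational normals, and area measures are weakly continuous for the Hausdorff topology \cite[Proposition 10.2]{Gr}. By monotonicity of $h_\mu(f^v,\sP_J)$ in $J$, Proposition \ref{poly} with $b=0$ extends to every convex domain.
\end{proof}

\subsection{Consequences}
The formula gives at once the analogue for CA of Hu's theorem \cite{Hu}.

\begin{coro}
If $f$ and $g$ are commuting CA and $\mu$ is invariant under $f$, $g$ and $\sigma$, then
$$h^d_\mu(fg,O)\leq h^d_\mu(f,O)+h^d_\mu(g,O).$$
Equality holds if and only if $m_N\{\lambda_1\lambda_2<0\}=0$ for $\sigma_O$-almost every $N$.
\end{coro}

As an illustration, let $f$ be a CA on the full shift with neighborhood $I\not\subset\{0\}$. Let $\mathbb I$ be the convex hull of $I\cup\{0\}$ and $h_{\mathbb I}(N)=\max_{i\in\mathbb I}i\cdot N$. As in \cite{Bu}, $f$ is \textbf{permutative} when its local rule is bijective in the coordinate of each nonzero vertex of $\mathbb I$.

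\begin{coro}
If $f$ is permutative and $\mu$ is invariant under $f$ and $\sigma$, then
$$h^d_\mu(f,O)=\frac{h_\mu(\sigma)}{p(O)}\int h_{\mathbb I}\,d\sigma_O .$$
\end{coro}

\begin{proof}
Let $N$ be rational and such that $h_{\mathbb I}(N)$ is attained at a single vertex $u$. For $\alpha\geq h_{\mathbb I}(N)$ we have $\cS_{N,\alpha}=\cL$, so $m_N$ is carried by $(-\infty,h_{\mathbb I}(N)]$.

Suppose $u\neq0$. If $x$ and $y$ differ at $i$, with $N\cdot i$ minimal, then $fx$ and $fy$ differ at $i-u$. Every front thus advances by exactly $h_{\mathbb I}(N)$ at each step. For $\alpha<h_{\mathbb I}(N)$ the atoms of $\cS_{N,\alpha}$ in $X$ are then points, and $\delta_N(\alpha)=0$.

Whether or not $u=0$, we get $\int\lambda^+dm_N=h_\mu(\sigma)h_{\mathbb I}(N)$. This extends to all $N$ by continuity.
\end{proof}

For the uniform measure, which is invariant, this value is the upper bound on the topological rescaled entropy proved in \cite{Bu}. The uniform measure therefore maximizes the rescaled entropy, as asked in \cite[Section 7]{Bu}.

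\section{Hausdorff dimension of slow perturbations}\label{haus}

In this section $d=k=1$ and $\mu$ is ergodic for $\sigma$. We take $m^\pm=m_{\pm1}$. Since $h_\mu(f,\sP_{[-n,n]})\to h_\mu(f)$, the entropy formula of Theorem \ref{one} is a case of Theorem \ref{two}. By symmetry it remains to compute $\dim_HW^+_\alpha(x)$. We write $h=h_\mu(\sigma)$, $m=m^+$ and, by \eqref{flux},
$$\Phi(\alpha)=\int(\lambda-\alpha)^+\,dm(\lambda)=\varphi_\cL(-\alpha,1).$$

A point $y$ is \textbf{generic} when, for every continuous $\psi:X\to\R$, the following averages tend to $\int\psi\,d\mu$:
\begin{itemize}
\item the average of $\psi(\sigma^iy)$ over $0\leq i<n$, and over $-n<i\leq0$;
\item the average of $\psi(\sigma^if^ty)$ over $(i,t)\in nD\cap\Z^2$, for each rectangle $D\subset\R\times\R_+$ with nonempty interior and sides parallel to the axes.
\end{itemize}
Almost every point is generic. Indeed the multiparameter ergodic theorem \cite[Chapter 6]{Kr} applies to rectangles with a corner at the origin, and the other rectangles follow by inclusion and exclusion. By approximation, the second property also holds for parallelograms.

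\subsection{Lower bound}
\begin{lemma}\label{low}
For each $\alpha$, the conditional measures of $\mu$ on the atoms of $\cS=\cS_{1,\alpha}$ are almost surely exact dimensional, of dimension $\delta_1(\alpha)$.
\end{lemma}

\begin{proof}
Let $I_j$ be the conditional information of $x_0$ given $\cS_{-je_0}\vee\cL$. The conditional information of $(x_0,\dots,x_{p-1})$ given $\cS$ is $\sum_{j<p}I_j\circ\sigma^j$. The $\sigma$-algebras $\cS_{-je_0}\vee\cL$ decrease. Hence $I_j$ converges almost surely, and $\sup_jI_j$ is integrable by Chung's maximal inequality. As in Breiman's proof of the Shannon--McMillan theorem, $\frac1p\sum_{j<p}I_j\circ\sigma^j$ then converges almost surely and in $L^1$ to a constant. By integration this constant is $\delta_1(\alpha)$.
\end{proof}

Let $\alpha'<\alpha$ with $\alpha'$ rational. For almost every $x$, the conditional measure on the atom of $\cS_{1,\alpha'}$ containing $x$ is carried by generic right perturbations of $x$ with exponent at most $\alpha'$. By the mass distribution principle and \eqref{distr},
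$$\dim_HW^+_\alpha(x)\geq\delta_1(\alpha')\geq m\{\lambda<\alpha'\}.$$
Letting $\alpha'\uparrow\alpha$, we get $\dim_HW^+_\alpha(x)\geq m\{\lambda<\alpha\}$ for almost every $x$ and all $\alpha$.

\subsection{Large deviations of the front}
The upper bound concerns all generic perturbations, not only those seen by a conditional measure. As in Bowen's estimate for generic points \cite{Bo}, we describe them by a common code. Fix $\alpha\in\R$ and $\beta>0$, and consider the finite, possibly empty, words
$$w_n(y)=y|_{[0,\beta n)},\qquad z_n(y)=(f^ny)|_{[-rn,-\alpha n)} .$$
A right perturbation $y$ of $x$ satisfies $\ell_n(x,y)\leq\alpha n$ if and only if $z_n(y)=z_n(x)$.

\begin{lemma}\label{code}
For $\epsilon>0$ there are probability vectors $\pi_n(w,z|y)$ on pairs of words, depending measurably on $y|_{(-\infty,0)}$ only, such that for every generic $y$ and all large $n$
$$\pi_n\big(w_n(y),z_n(y)\,\big|\,y\big)\geq e^{-n(\beta h+\Phi(\alpha+\beta)+\epsilon)} .$$
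\end{lemma}

\begin{proof}
Let $\eta>0$. By the definition and the continuity of the flux, there are integers $b$ and $T\geq1$ with
$$b/T\geq-(\alpha+\beta),\qquad H(\cL_{(b,T)}|\cL)\leq T(\Phi(\alpha+\beta)+\eta).$$
By martingale convergence there are strictly positive probability vectors $\kappa_0(\cdot|y)$ on $\cA$ and $\kappa(\cdot|y)$ on $\cA^{[-rT,b)}$, depending on finitely many negative coordinates of $y$, such that the continuous functions
$$\psi_0(y)=-\log\kappa_0(y_0|y),\qquad\psi(y)=-\log\kappa\big((f^Ty)|_{[-rT,b)}\,\big|\,y\big)$$
satisfy $\int\psi_0\,d\mu\leq h+\eta$ and $\int\psi\,d\mu\leq T(\Phi(\alpha+\beta)+2\eta)$.

Extend the local rule of $f$ arbitrarily to all words. For large $n$, starting from $y|_{(-\infty,0)}$, we make the following random guesses.
\begin{enumerate}
\item Guess successively the $y_i$ with $0\leq i<(\beta+3\eta)n$, using $\kappa_0$.
\item Choose an integer point $(j,s)$ uniformly in $[(\beta+\eta)n,(\beta+2\eta)n)\times[0,T)$. Compute $f^sy$ on $(-\infty,j)$ with the local rule.
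\item For $l=0,1,\dots$, as long as $s+(l+1)T\leq n$, guess $f^{s+(l+1)T}y$ on $(-\infty,j+(l+1)b)$ from $f^{s+lT}y$ on $(-\infty,j+lb)$, using the local rule and $\kappa$.
\item Apply the local rule fewer than $T$ times to reach time $n$.
\end{enumerate}
The last half-line extends at least to $j+nb/T-2|b|-rT$, which exceeds $-\alpha n$ for large $n$. We have thus guessed $(w_n(y),z_n(y))$, and we let $\pi_n(\cdot|y)$ be the law of this guess.

Let $y$ be generic. The first step is correct with probability
$$\exp\Big(-\sum_{0\leq i<(\beta+3\eta)n}\psi_0(\sigma^iy)\Big)\geq e^{-n(\beta+3\eta)(h+\eta)-o(n)}.$$
Given this event and $(j,s)$, the third step is correct with probability $e^{-S(j,s)}$, where
$$S(j,s)=\sum_l\psi(\sigma^{j+lb}f^{s+lT}y).$$
When $j,s,l$ vary, the points $(j+lb,s+lT)$ are distinct. Up to $O(n)$ exceptions they are the integer points of $nD$, for a fixed parallelogram $D$ of area $\eta$. By genericity,
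$$\sum_{j,s}S(j,s)=\eta n^2\int\psi\,d\mu+o(n^2).$$
There are $\eta nT+O(1)$ pairs $(j,s)$, so one of them satisfies $S(j,s)\leq n(\Phi(\alpha+\beta)+2\eta)+o(n)$. This pair is chosen with probability $e^{-o(n)}$. The lemma follows by taking $\eta$ small.
\end{proof}

Let $\mu_x$ be the conditional measure of $\mu$ given $x|_{(-\infty,0)}$. It is the law of a random right perturbation of $x$. Put
$$J_n(x)=-\log\mu_x\{y,\ \ell_n(x,y)\leq\alpha n\}.$$
This is the conditional information of $z_n$ given $\cL$. Let $\bar\pi_n(z|x)=\sum_w\pi_n(w,z|x)$. The expectation of $\bar\pi_n(z_n(x)|x)\,e^{J_n(x)}$ is at most $1$. As in \cite{AC}, Markov's inequality and the Borel--Cantelli lemma give, for almost every $x$ and all large $n$,
\begin{equation}\label{bc}
\bar\pi_n(z_n(x)|x)\leq n^2e^{-J_n(x)} .
\end{equation}

\begin{prop}\label{ldp}
For every $\alpha\in\R$ we have, in $L^1(\mu)$,
$$-\frac1n\log\mu_x\{y,\ \ell_n(x,y)\leq\alpha n\}\xrightarrow{n\to\infty}\int(\lambda-\alpha)^+\,dm(\lambda).$$
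\end{prop}

\begin{proof}
Lemma \ref{code} and \eqref{bc}, with $\beta$ and $\epsilon$ tending to $0$, show that $\limsup_nJ_n/n\leq\Phi(\alpha)$ almost surely. Since $z_n$ takes at most $e^{Cn}$ values, we have $\mu\{J_n>Cn+t\}\leq e^{-t}$, so $(J_n/n)$ is uniformly integrable. Hence $\int(J_n/n-\Phi(\alpha))^+d\mu\to0$. On the other hand
$$\int J_n\,d\mu=H(\cL_{(\lceil-\alpha n\rceil,n)}|\cL)\geq\varphi_\cL(\lceil-\alpha n\rceil,n)\geq n\Phi(\alpha).\qedhere$$
\end{proof}

For $\alpha=0$ this gives another reading of Theorem \ref{one}. On each side, the probability that a random perturbation is still confined to its half-line at time $n$ decays at an exponential rate, and $h_\mu(f)$ is the sum of the two rates.

\subsection{Upper bound}
\begin{proof}[End of the proof of Theorem \ref{one}]
Fix rational numbers $\alpha$ and $\beta,\epsilon>0$. By Proposition \ref{ldp} we may assume that $J_n(x)/n\to\Phi(\alpha)$ along a subsequence, and that \eqref{bc} holds at $x$.

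Let $Y_M$ be the set of $y\in W^+_\alpha(x)$ which satisfy $\ell_n(x,y)\leq\alpha n$ and the inequality of Lemma \ref{code} for all $n\geq M$. Then $W^+_\alpha(x)=\bigcup_MY_M$. For $y\in Y_M$ and $n\geq M$ we have $z_n(y)=z_n(x)$ and $\pi_n(\cdot|y)=\pi_n(\cdot|x)$. Summing over the words $w_n(y)$ and using \eqref{bc}, we obtain for large $n$
$$\sharp\{w_n(y),\ y\in Y_M\}\leq n^2e^{-J_n(x)}\,e^{n(\beta h+\Phi(\alpha+\beta)+\epsilon)} .$$
Each of these words determines a subset of $Y_M$ of diameter at most $e^{-\beta n}$. Using these covers along the subsequence, and the countable stability of Hausdorff dimension, we get
$$\dim_HW^+_\alpha(x)\leq h+\frac{\Phi(\alpha+\beta)-\Phi(\alpha)+\epsilon}\beta .$$
Let $\epsilon$ and then $\beta$ go to $0$. The right derivative of $\Phi$ at $\alpha$ is $-m\{\lambda>\alpha\}$, so $\dim_HW^+_\alpha(x)\leq m\{\lambda\leq\alpha\}$ for almost every $x$ and all rational $\alpha$.

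For real $\alpha$, the set $W^+_\alpha(x)$ is the union of the $W^+_{\alpha'}(x)$ over rational $\alpha'<\alpha$. Its dimension is therefore at most $m\{\lambda<\alpha\}$.
\end{proof}

\section{Entropy formula for expansive actions}\label{exp}

On a general compact space the local rule only holds up to an exponentially small error. This is enough to apply Theorem \ref{abs}, with $\Gamma$ trivial.

\begin{proof}[Proof of Theorem \ref{three}]
We may assume that the space $Y$ is infinite and that $n=k+1\geq2$. A root of an expansive homeomorphism is expansive. We can therefore write $\Z^n=\Z\times\Z^k$ in such a way that $S=T^{(1,0)}$ is expansive.

\emph{An approximate local rule.} By a theorem of Fathi \cite[Theorem 5.1]{Fa}, there are a compatible distance $\mathsf d$ and constants $c>0$, $\theta>1$ such that $\mathsf d(y,y')\leq c\theta^{-p}$ whenever $\mathsf d(S^jy,S^jy')<c$ for all $|j|\leq p$. Choose an integer $r\geq1$ such that the maps $T^{(0,\pm\varepsilon_j)}$ send points at distance at most $c\theta^{-r}$ to points at distance less than $c$. By induction on $|v|_1=\sum_j|v_j|$, the same hypothesis on $y,y'$ then implies
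$$\mathsf d(T^{(0,v)}y,T^{(0,v)}y')\leq c\,\theta^{r|v|_1-p}\qquad\text{if }p\geq r|v|_1 .$$

Cover $Y$ by finitely many balls $B(z,t_z)$ with $t_z<c/2$, where $t\mapsto\mu(B(z,t))$ is differentiable at $t_z$. Let $\sP$ be the partition they generate. The points within distance $t$ of another atom of $\sP$ form a set of measure $O(t)$. Put $\sP_u=T^{-u}\sP$. There is then a constant $C$ such that for all $a$, $v$ and $p\geq0$
\begin{equation}\label{loc}
H\Big(\sP_{(a,v)}\ \Big|\ \bigvee_{|j-a|\leq p}\sP_{(j,0)}\Big)\leq C\theta^{r|v|_1-p} .
\end{equation}
Indeed, the conditioning atoms which meet two atoms of $\sP_{(a,v)}$ have total measure $O(\theta^{r|v|_1-p})$.

\emph{The two fluxes.} Let $\cL=\bigvee_{a<0}\sP_{(a,0)}$, and let $\cB\supset\cL$ be generated by all the $\sP_{(a,v)}$ with $a<-2r|v|_1$. Summing \eqref{loc} with $p=|a|-1$ shows that $H(\cB|\cL)<\infty$ and that $H(\cL_u|\cL)<\infty$ for all $u$. Moreover
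$$H(\cB_{pu}|\cB)-H(\cB|\cL)\leq H(\cL_{[0,p]u}|\cL)\leq H(\cB_{[0,p]u}|\cB)+H(\cB|\cL).$$
In particular $\cB$ is admissible for the basis $(1,0)$, $(2r,\varepsilon_j)$. Divide by $p$, and use Lemma \ref{past} together with \eqref{ces}, which also holds for $\cL$. By Theorem \ref{abs} we get
$$\varphi(u):=H(\cL_u|\cL^u)=\varphi_\cB(u)=\int\chi(u)^+\,dm_\cB(\chi).$$
In the same way $\cL'=\bigvee_{a\geq0}\sP_{(a,0)}$ gives $\varphi'(u):=H(\cL'_u|(\cL')^u)=\int\chi(u)^+dm'(\chi)$ for some finite compactly supported measure $m'$.

\emph{The entropy.} Fix $u$. The partitions $\sQ=\bigvee_{-p\leq a<p}\sP_{(a,0)}$ increase with $p$ to the Borel $\sigma$-algebra, so
$$h_\mu(T^u)=\lim_pH(\sQ_u|\sQ^u).$$
Fix $l$ and write $\sQ_u=\mathsf E'\vee\mathsf M\vee\mathsf E$, where $\mathsf E'$ and $\mathsf E$ are the joins of the first $l$ and of the last $l$ factors, and $\mathsf M$ is the join of the others. By \eqref{loc}, $H(\mathsf M|\sQ)=O(\theta^{-l})$ uniformly in $p$. By invariance and martingale convergence,
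$$\lim_pH(\mathsf E|\sQ^u)=H\Big(\bigvee_{-l\leq a<0}\sP_{(a,0)+u}\ \Big|\ \cL^u\Big)=:\varphi_l(u),$$
and $\varphi_l(u)\uparrow\varphi(u)$ as $l\to\infty$. Likewise $H(\mathsf E'|\sQ^u)$ has a limit $\varphi'_l(u)$, which increases to $\varphi'(u)$.

Since $\sQ\subset\cL_{(p,0)}$, we also have
$$H(\mathsf E|\sQ^u\vee\mathsf E')\geq\varphi_l(u)-H(\mathsf E'|\cL_{(p,0)}),$$
and the last term tends to $0$ as $p\to\infty$ by \eqref{loc}. Thus $H(\mathsf E\vee\mathsf E'|\sQ^u)\to\varphi_l(u)+\varphi'_l(u)$. Letting $l\to\infty$ we obtain
$$h_\mu(T^u)=\varphi(u)+\varphi'(u)=\int\chi(u)^+\,d(m_\cB+m')(\chi).$$
As $h_\mu(T^u)=h_\mu(T^{-u})$, the measure $m=\frac12(m_\cB+m')$ has the required property.
\end{proof}

\end{document}
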